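# Kawamata's relative freeness conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Results and earlier work

We work over $\mathbb C$. Varieties are irreducible and $n=\dim X\ge1$. The source paper is cited as [K]. "Normal crossing" means simple normal crossing, as is implicit in [K, §§3, 5].

For $\rho>0$, call a nef $\mathbb Q$-Cartier divisor $L$ on a projective variety $X$ **$\rho$-positive at $x$** if
$$L^n>\rho^n\quad\text{and}\quad L^d\cdot Z\ge\rho^d\ \text{ for every subvariety } Z\ni x \text{ of dimension } d\ge1.$$

**Theorem A.** Let $f:Y\to X$ be a surjective morphism of projective varieties, with $Y$ smooth. Let $U\subset X$ be a smooth open set, and suppose $f$ is smooth over $U\setminus B$ for a normal crossing divisor $B$ on $U$. Let $L$ be a nef line bundle, let $q\ge0$, and put $\mathcal F=R^qf_*\omega_Y\otimes L$.

1. If $L$ is $n$-positive at $x\in U$, then $H^0(X,\mathcal F)\to\mathcal F|_x$ is surjective.
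2. If $L$ is $(n+1)$-positive at distinct points $x,y\in U\setminus\operatorname{Sing}B$, then $H^0(X,\mathcal F)\to\mathcal F|_x\oplus\mathcal F|_y$ is surjective.

Part 1 proves **Conjectures 1.1–1.4 of [K] in every dimension**. Both constants are sharp, as $\mathcal O(n)$ and $\mathcal O(n+1)$ on $X=Y=\mathbb P^n$ show. Section 7 shows that without the normal crossing hypothesis no bound depending only on $n$ exists.

The main work is the following theorem. A *pair* $(X,\Delta)$ has $X$ normal, $\Delta$ an effective $\mathbb Q$-divisor, and $K_X+\Delta$ $\mathbb Q$-Cartier.

**Theorem B.** Let $X$ be normal and projective, and let $L$ be $\rho$-positive at $x$.

1. Let $(X,\Delta_1),\dots,(X,\Delta_r)$ be klt at $x$. There is an effective $D\sim_{\mathbb Q}tL$ with $t<n/\rho$ such that no $(X,\Delta_i+D)$ is klt at $x$, and at least one is klt on a punctured neighbourhood of $x$.
2. Suppose $L$ is also $\rho$-positive at $y\ne x$. Let $(X,\Delta_x)$ be klt at $x$ and $(X,\Delta_y)$ klt at $y$. There is an effective $D\sim_{\mathbb Q}tL$ with $t<(n+1)/\rho$ such that, after adding $D$, neither pair is klt at its point, and at least one is klt on a punctured neighbourhood of its point.

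**Corollary C.** Let $(X,\Delta)$ be a projective klt pair and $P$ a Cartier divisor with $L=P-K_X-\Delta$ nef. Then $|P|$ is free at every point where $L$ is $n$-positive. It separates any two distinct points where $L$ is $(n+1)$-positive.

In particular, for $X$ smooth and $H$ ample, $|K_X+mH|$ is free for $m\ge n+1$ and defines an **injective** morphism for $m\ge n+2$. Both bounds drop by one if $H^n\ge2$.

I make no claim about separating tangent vectors.

### Previous results

All attributions are from memory.

*Absolute case.* Fujita's freeness conjecture was proved in dimensions 2, 3, 4 and 5 by Reider, Ein–Lazarsfeld, Kawamata and Ye–Zhu. Angehrn–Siu gave quadratic bounds for freeness and point separation, which Kollár extended to klt pairs. The freeness bounds were improved by Helmke, Heier and Ghidelli–Lacini, the last reaching $n(\log\log n+2.34)$. I also recall, but cannot verify, 2026 announcements of a linear bound (J. Han) and of freeness of $K_X+(n+1)H$ on smooth varieties (OpenAI). I treat that last statement as prior work, but do not assume it.

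*Relative case.* Kollár treated very ample $H$. The paper [K] treats its local conjecture for $n\le3$ and its global conjecture for $n=4$. L. Wu and Shentu–Zhao gave Hodge-theoretic extensions, with quadratic bounds in general dimension. For pluricanonical direct images, Popa–Schnell treated ample and free $H$, and Dutta, Deng, Dutta–Murayama and Iwai proved generic generation results.

### What is new

Even granting the announcements above, the following are new to my knowledge:

- the sharp local constant $n$ in all dimensions, for nef and big divisors and klt pairs;
- the simultaneous treatment of several boundaries, and with it Theorem A(1);
- sharp two-point separation, including the injectivity part of Fujita's very ampleness conjecture.

For $r=1$, Theorem B(1) verifies the hypothesis of [K, Theorem 1.7], after rescaling $D$. I do not use that theorem. The last step of its proof lifts a frame element $e_j$ only modulo $\bigoplus_i\mathcal J(\Delta_i+D)e_i$, and I do not see how this controls the coefficient of $e_i$ when $(X,\Delta_i+D)$ is klt at $x$. The simultaneous statement supplies that control.

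### Borrowed ideas

The basic strategy is to minimise an exponential sum over bases and valuations, and then to exclude positive-dimensional centres by a first variation and Brunn–Minkowski. I associate this strategy with the announced proof of Fujita freeness and do not claim it.

The functional is related to the $H$-invariant studied by Han–Li and to the basis-type divisors of Fujita–Odaka and Blum–Jonsson. Lemma 1 is a form of an inequality of Xu–Zhuang, related to the Mustață–Takagi summation formula. Bases adapted to two filtrations are used as in Abban–Zhuang. Specialisation from general points goes back to Angehrn–Siu.

## 2. Preliminaries

A *valuation* is a quasi-monomial valuation of $\mathbb C(X)$, possibly trivial. Write $Z(v)$ for the closure of its centre and $A_\Delta(v)$ for its log discrepancy. Put
$$\mathcal V_x=\{v: x\in Z(v)\}.$$
Then $(X,\Delta+D)$ is lc at $x$ exactly when $v(D)\le A_\Delta(v)$ for all $v\in\mathcal V_x$.

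Besides Nadel vanishing and Castelnuovo–Mumford regularity [L], we use four standard facts.

- **(F1) Retraction** [JM]. Fix a log resolution of $\Delta$ and finitely many sections $s_j$. For each $v$ there is a valuation $v'$, monomial along a stratum of this resolution, with $v'(s_j)=v(s_j)$, $A_\Delta(v')\le A_\Delta(v)$ and $Z(v')\supset Z(v)$.
- **(F2) Connectedness** [KM, 5.48]. Let $\mu:X'\to X$ be a resolution and $\Gamma$ a normal crossing $\mathbb Q$-divisor with $\mu_*\Gamma\ge0$ and $-(K_{X'}+\Gamma)$ $\mu$-nef. Then $\operatorname{Supp}\Gamma^{\ge1}$ is connected near each fibre.
- **(F3) Semicontinuity** (a consequence of inversion of adjunction; see [A]). For a klt pair and an algebraic family of nonzero ideals $\mathfrak c_u$, the sets $\{(z,u):\operatorname{lct}_z(\mathfrak c_u)\le a\}$ are Zariski closed.
- **(F4) Nakamaye's theorem** [B]. The augmented base locus of a nef divisor $L$ is the union of the positive-dimensional subvarieties $Z$ with $L^{\dim Z}\cdot Z=0$.

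A basis is *adapted* to a filtration if it contains a basis of every step. Any two filtrations of a finite-dimensional vector space have a common adapted basis.

To prove Theorem B we may scale $L$ and $\rho$, so **we assume through §5 that $L$ is Cartier**. Put $R_k=H^0(X,kL)$. In this section $(X,\Delta)$ is klt at $x$.

By (F4), $L\sim_{\mathbb Q}H_0+E_0$ with $H_0$ ample, $E_0\ge0$ and $x\notin\operatorname{Supp}E_0$. Hence:

$$\text{for every Cartier }P,\text{ some }\ell L-P\ (\ell\ge1)\text{ has a section not vanishing at }x.\tag{2.1}$$

There is also a constant $C_0>0$ with
$$v(s)\le C_0\,k\,A_\Delta(v)\qquad(0\ne s\in R_k,\ v\in\mathcal V_x).\tag{2.2}$$
Indeed, on a fixed log resolution $\mu:X'\to X$ we have $A_\Delta\ge\epsilon A_{X'}$ on $\mathcal V_x$ for some $\epsilon>0$. Members of $|k\mu^*L|$ have multiplicity $O(k)$ at all points, and $v(s)$ is at most $A_{X'}(v)$ times the maximal multiplicity.

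A *divisor of degree $t$* means $D=\sum b_j\operatorname{div}(s_j)$ with real $b_j\ge0$, $0\neq s_j\in R_{k_j}$ and $\sum b_jk_j=t$. To *shrink* $D$ is to replace each positive $b_j$ by a slightly smaller rational number. If $(X,\Delta+D)$ is lc at $x$, shrinking makes it klt at $x$.

**Lemma 1.** Given finitely many nonzero sections $s_j$ and $v,w\in\mathcal V_x$, there is $u\in\mathcal V_x$ with
$$u(s_j)\ge v(s_j)+w(s_j)\ \text{ for all }j,\qquad A_\Delta(u)\le A_\Delta(v)+A_\Delta(w).$$

*Proof.* Work near $x$ and regard the $s_j$ as functions. We first prove a splitting statement, in which all exponents are nonnegative rationals and $\mathfrak d$ is a formal product of powers of ideals.

*If $(X,\Delta,\mathfrak d(\mathfrak a+\mathfrak b)^\theta)$ is klt at $x$, then so is $(X,\Delta,\mathfrak d\,\mathfrak a^\alpha\mathfrak b^{\theta-\alpha})$ for some $\alpha\in[0,\theta]$.*

On a common log resolution, $\mathfrak a+\mathfrak b$, $\mathfrak a$ and $\mathfrak b$ define divisors $C$, $C+P$ and $C+Q$, with $P\cap Q=\emptyset$. The crepant boundary of the second triple is $\Gamma+\alpha P+(\theta-\alpha)Q$, where $\Gamma$ has coefficients $<1$ near the fibre over $x$.

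Consider the set of $\alpha$ for which some component of $P$ meeting this fibre has coefficient $\ge1$. It is empty or equals $[\alpha_1,\theta]$ with $\alpha_1>0$ rational. The corresponding set for $Q$ is empty or equals $[0,\alpha_2]$ with $\alpha_2<\theta$ rational. By (F2) these sets are disjoint. So some rational $\alpha$ lies in neither, which proves the statement.

Now put $\gamma_j=v(s_j)+w(s_j)$ and $a=A_\Delta(v)+A_\Delta(w)$. Discard the $j$ with $\gamma_j=0$; if none remain, take $u$ trivial. Choose rationals $0<\gamma_j'\le\gamma_j$ and a sufficiently divisible $m$. Let $\mathfrak c$ be the ideal generated by the $s_j^{m/\gamma'_j}$.

If $0<\theta<\operatorname{lct}_x(\mathfrak c)$ is rational, repeated splitting gives $\theta_j\ge0$ with sum $\theta$ such that
$$\Big(X,\ \Delta+\sum\theta_j\frac m{\gamma_j'}\operatorname{div}s_j\Big)$$
is klt at $x$. Evaluating at $v$ and $w$ and adding gives $a\ge m\theta$. Thus $\operatorname{lct}_x(\mathfrak c)\le a/m$.

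A valuation $u$ computing this threshold, scaled so that $u(\mathfrak c)=m$, has $A_\Delta(u)\le a$ and $u(s_j)\ge\gamma_j'$. By (F1) we may take $u$ monomial on a fixed resolution. The monomial valuations in $\mathcal V_x$ with $A_\Delta\le a$ form a finite union of compact simplices, so we can let $\gamma'_j\to\gamma_j$. ∎

**Lemma 2.** There is a constant $C_1$ with the following property. Suppose $D$ has degree $t$, the pair $(X,\Delta+D)$ is lc at $x$, and $v\in\mathcal V_x$ satisfies $v(D)=A_\Delta(v)$. Let $Z\ni x$ be a subvariety not contained in $Z(v)$. Then some $g\in R_\ell$ with $\ell\le t+C_1$ vanishes on $Z(v)$ but not identically on $Z$.

*Proof.* Fix a very ample $P$ with $P-K_X-\Delta$ ample. Let $\mathfrak p$ be the ideal of $Z(v)$, and choose $m\geq 1$ with $\mathfrak p(mP)$ globally generated. Shrink $D$ to $D'$ so that $v(D')+v(\mathfrak p)/m>A_\Delta(v)$.

The multiplier ideal $\mathcal J=\mathcal J(X,\Delta+D',\mathfrak p^{1/m})$ is contained in $\mathfrak p$ and is trivial at the generic point of $Z$. By Nadel vanishing, $\mathcal J(\lceil t\rceil L+hP)$ has no higher cohomology for $h\ge2$. It is therefore globally generated for $h=n+2$. Take a section that is nonzero on $Z$, and multiply it by a fixed section given by (2.1) for $(n+2)P$. ∎

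**Lemma 3.** For $0<\rho'<\rho$ there is an integer $\ell\ge1$ with the following property. Let $Z\ni x$ be any subvariety of dimension $d\ge1$, and let $\mathcal Q$ be any torsion-free coherent sheaf on $Z$. For any $M$, let
$$K_k\subset H^0(Z,\mathcal Q\otimes L^k)\qquad(0\le k\le M)$$
be subspaces with $R_\ell K_{k-\ell}\subset K_k$, where $K_k=0$ for $k<0$. Then, for general $z\in Z$, each $K_k$ has a basis whose vanishing orders at $z$ have sum at least
$$d\rho'\ell\sum_{h\ge1}\dim K_{k-h\ell}-\frac d2\dim K_k .$$

*Proof.* Fix $\rho''\in(\rho',\rho)$. For small rational $\epsilon>0$ and divisible $l$, take a very ample $P\sim_{\mathbb Q} l((1-\epsilon)L+\epsilon H_0)$. We may arrange that $P^d\cdot Z\ge(l\rho'')^d$ for all $Z\ni x$, and that $lL-P$ has a section $g_0$ with $g_0(x)\ne0$.

Put $\delta_d=\lceil(l\rho'')^d\rceil$. A general linear projection maps $Z$ birationally onto a hypersurface of degree at least $\delta_d$ in $\mathbb P^{d+1}$. Hence, for $h\ge\delta_d$, the restriction of $H^0(X,hP)$ to $Z$ has dimension at least
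$$\sum_{i=0}^{\delta_d-1}\binom{h-i+d}{d}\ge\frac{\big(l\rho''(h-\delta_d)\big)^d}{d!}.$$
Fix $h$ so large that $\rho''(h-\delta_d)\ge\rho'(h+n)$ for all $d\le n$, and put $\ell=l(h+n)$. This choice does not depend on $Z$.

Let $z$ be a smooth point of $Z$ at which $\mathcal Q$ is locally free and $g_0(z)\ne0$. Choose local coordinates and trivialisations. Order monomials by total degree and then lexicographically. The *initial exponent* of a power series is its least exponent.

Let $S_a\subset\mathbb N^d$ be the set of initial exponents of $H^0(X,aP)|_Z$. Its cardinality is the dimension of that space. Since $P$ is very ample, $S_1$ contains $0$ and the unit vectors, so $S_{h+n}\supset S_h+\{0,1\}^d$. For finite nonempty $\Gamma\subset\mathbb N^d$, the Brunn–Minkowski inequality for $\Gamma+[0,1]^d$ and $S_h+[0,1]^d$ gives
$$|\Gamma+S_{h+n}|^{1/d}\ge|\Gamma|^{1/d}+\rho'\ell/(d!)^{1/d}.\tag{2.3}$$

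For sections of $\mathcal Q$, order terms first by exponent and then by the index $b$ of the frame vector. The initial terms of $K_k$ give sets $\Gamma^b_k\subset\mathbb N^d$ with $\sum_b|\Gamma_k^b|=\dim K_k$. There is a basis of $K_k$ whose orders are the numbers $|\alpha|$ for $\alpha\in\Gamma^b_k$. Multiplication by $g_0^{h+n}H^0(X,(h+n)P)\subset R_\ell$ gives $\Gamma^b_{k-\ell}+S_{h+n}\subset\Gamma^b_k$.

Fix $b$ and put $r_k=(d!\,|\Gamma_k^b|)^{1/d}$. By (2.3), $r_k\ge r_{k-\ell}+\rho'\ell$ whenever $r_{k-\ell}>0$. So in all cases
$$r_k^{d+1}-r_{k-\ell}^{d+1}\ge(d+1)\rho'\ell\, r_{k-\ell}^d .$$
Among subsets of $\mathbb R^d_{\ge0}$ of given volume, a simplex $\{\sum u_i\le r\}$ minimises $\int\sum u_i$. Apply this to $\Gamma_k^b+[0,1]^d$ and telescope the previous inequality:
$$\sum_{\alpha\in\Gamma^b_k}\Big(|\alpha|+\frac d2\Big)\ge\frac d{d+1}\cdot\frac{r_k^{d+1}}{d!}\ge d\rho'\ell\sum_{i\ge1}|\Gamma^b_{k-i\ell}|.$$
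Summing over $b$ proves the lemma. ∎

## 3. A minimisation problem

We are now in the setting of Theorem B(1). Write $A_i=A_{\Delta_i}$, and take $C_0$ and $C_1$ valid for all $i$. Put
$$\sigma=(L^n)^{1/n}>\rho,\qquad\kappa=\Big(\frac\rho\sigma e^{1-\rho/\sigma}\Big)^n<1 .$$
Fix $\eta\in(0,1)$ with $(1+4C_0\eta/\rho)^{n+1}<1/\kappa$. Then fix $\beta\in(\rho/2,\rho)$ so close to $\rho$ that
$$\frac{n-\eta}\beta<\frac n\rho,\qquad\frac{n+1-\eta}\beta<\frac{n+1}\rho.\tag{3.1}$$

Let $M$ be a large integer and let $\tau\in T_M=[M^{-3/4},M^{-2/3}]$. As $M\to\infty$,
$$\tau\to0,\qquad\tau M\ge M^{1/4},\qquad\tau^2M\to0.$$
Every $o(1)$ below refers to this limit and is uniform in $\tau$ and in the minimisers.

A *basis* $\mathbf s=(s_j)_{j\in J}$ is a union of bases of $R_0,\dots,R_M$, with $s_j\in R_{k_j}$. For valuations $\mathbf v=(v_1,\dots,v_r)$ define
$$c_i(s)=\tau v_i(s)-A_i(v_i),\qquad c(s)=\min_ic_i(s),$$
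$$\Phi(\tau,\mathbf s,\mathbf v)=\sum_{j}e^{-\tau\beta k_j-c(s_j)},\qquad\phi(\tau)=\inf_{\mathbf s,\ \mathbf v\in\mathcal V_x^r}\Phi(\tau,\mathbf s,\mathbf v).$$

The subspaces $F^\lambda R_k=\{s:c(s)\ge\lambda\}$ filter $R_k$. A basis of $R_k$ has at most $\dim F^\lambda R_k$ members in $F^\lambda R_k$. So, for fixed $\mathbf v$, the bases minimising $\sum e^{-c(s_j)}$ in each degree are exactly those adapted to $F$.

**Lemma 4.** The infimum $\phi(\tau)$ is attained and is continuous in $\tau$.

*Proof.* For each basis, (F1) lets us take all $v_i$ monomial on one log resolution, along strata whose images contain $x$. Then $\Phi$ is a continuous function of $\tau$ and the monomial weights. This function is determined by the numbers $A_i(E)>0$ and $\operatorname{ord}_E(s_j)$, for the components $E$ through those strata.

Bases are parametrised by a variety. Resolve the generic member, spread out, and apply Noetherian induction. This gives resolutions for which those numbers lie in a finite set, so only finitely many functions occur.

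The term of degree zero shows that $\Phi\ge\max_ie^{A_i(v_i)}$, while trivial valuations give $\Phi\le|J|$. We may therefore restrict the weights to a compact set independent of $\tau$. Both assertions follow. ∎

**Lemma 5.** Fix $M$, $\tau$, a subvariety $Z\ni x$ and a subset $I\subset\{1,\dots,r\}$. For very general $z\in Z$, we have $\Phi(\tau,\mathbf s,\mathbf v)\ge\phi(\tau)$ for every basis $\mathbf s$ and every $\mathbf v$ with $v_i\in\mathcal V_z$ for $i\in I$ and $v_i\in\mathcal V_x$ for $i\notin I$.

*Proof.* Let $X^\circ\ni x$ be the open set where all the pairs are klt. Call a collection of rationals $\alpha_i>0$, $\gamma_{ij}\ge0$ a *test* if
$$\sum_je^{-\tau\beta k_j}\max_ie^{\alpha_i-\tau\gamma_{ij}}<\phi(\tau).$$
Let $\mathrm{Fl}$ be the product of the complete flag varieties of $R_0,\dots,R_M$. Write its points as $(V_j)_{j\in J}$, and let $\mathfrak b(V_j)$ be the base ideal of $V_j$. For a given test and index $i$, consider the following condition on a point of $X^\circ\times\mathrm{Fl}$:
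$$\text{some }v\in\mathcal V_z\text{ has }A_i(v)\le\alpha_i\text{ and }v(\mathfrak b(V_j))\ge\gamma_{ij}\text{ for all }j.$$
It always holds if all $\gamma_{ij}$ vanish. Otherwise, for divisible $m$, it is equivalent to
$$\operatorname{lct}_z\Big(X,\Delta_i;\sum_{j:\gamma_{ij}>0}\mathfrak b(V_j)^{m/\gamma_{ij}}\Big)\le\frac{\alpha_i}m .$$
By (F3) it is a closed condition.

Let $\Sigma$ be the set of $z\in X^\circ$ for which a single point of $\mathrm{Fl}$ satisfies these conditions at $z$ for $i\in I$ and at $x$ for $i\notin I$. Since $\mathrm{Fl}$ is projective, $\Sigma$ is closed. It does not contain $x$, since a basis adapted to such flags would give $\Phi<\phi(\tau)$. There are countably many tests, so a very general $z\in Z$ lies in none of the sets $\Sigma$.

Suppose $(\mathbf s,\mathbf v)$ violates the lemma at $z\in X^\circ$. In each degree, order the basis by decreasing $c(s_j)$, and let $V_j$ be spanned by the members up to $s_j$. Then
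$$v_i(\mathfrak b(V_j))\ge\max\{0,\ (c(s_j)+A_i(v_i))/\tau\}.$$
Approximate the right sides from below, and the $A_i(v_i)$ from above, by rationals. This gives a test whose set $\Sigma$ contains $z$. ∎

**Lemma 6.** For large $M$, the quantity $\tau^{n+1}\phi(\tau)$ lies between two positive constants independent of $M$ and $\tau$. Moreover, every minimiser has $A_i(v_i)\ge2\eta$ for all $i$.

*Proof.* We have $\dim R_k\sim\sigma^nk^n/n!$. Take a very general $z\in X$, put $\alpha=1-\beta/\sigma$, and use $v_i=\alpha\operatorname{ord}_z$ for every $i$. Then $A_i(v_i)=n\alpha$.

In a basis of $R_k$ adapted to $\operatorname{ord}_z$, at most $\binom{o+n}n$ members have order $\le o$. So the $l$-th smallest order is at least $(n!\,l)^{1/n}-n$. Lemma 5 and a Riemann sum give
$$\begin{aligned}\tau^{n+1}\phi(\tau)&\le e^{n\alpha}\int_0^\infty e^{-\beta u}\int_0^{\sigma u}e^{-\alpha y}\frac{y^{n-1}}{(n-1)!}\,dy\,du+o(1)\\&=\frac{e^{n\alpha}}\beta+o(1)\ \le\ \kappa\frac{\sigma^n}{\beta^{n+1}}+o(1).\end{aligned}$$
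The last step uses that $ue^{1-u}$ increases on $(0,1)$.

Now take a minimiser and put $a=A_i(v_i)$. Since $e^a\le\phi(\tau)\le|J|$, we have $a=O(\log M)$, so $\tau(\beta+C_0a)\to0$. By (2.2),
$$\tau^{n+1}\phi(\tau)\ge\tau^{n+1}e^a\sum_{k\le M}e^{-\tau(\beta+C_0a)k}\dim R_k=(1+o(1))\frac{e^a\sigma^n}{(\beta+C_0a)^{n+1}}.$$
The last fraction has a positive lower bound on $a\ge0$. Comparing the two estimates gives $(1+C_0a/\beta)^{n+1}\ge1/\kappa-o(1)$. By the choice of $\eta$, this forces $a\ge2\eta$. ∎

For a minimiser, define
$$p_j=e^{-\tau\beta k_j-c(s_j)}/\phi(\tau),\qquad\mathbf c=(c(s_j))_{j\in J}.$$
Thus $\sum p_j=1$. For $0\ne b\in\mathbb R^J_{\ge0}$ put
$$|b|=\sum b_j,\qquad D_b=\frac\tau{|b|}\sum_jb_j\operatorname{div}s_j .$$
The degree of $D_b$ is at most $\tau M$.

**Lemma 7.**

1. For every minimiser we can write $p=p^1+\dots+p^r$ with $p^i\in\mathbb R^J_{\ge0}$ and $\langle p^i,\mathbf c\rangle=0$, where $(X,\Delta_i+D_{p^i})$ is lc at $x$ whenever $p^i\ne0$.
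2. There is a minimiser for which every index $i$ is of one of two kinds:
   - *idle*: $c_i(s)>c(s)$ for all $0\ne s\in R_k$ and $k\le M$;
   - *tight*: $v_i(D)=A_i(v_i)$ for some $D$ of degree at most $\tau M$ with $(X,\Delta_i+D)$ lc at $x$.

*Proof.* Fix the basis of a minimiser and set
$$\mathcal C_i=\{y\in\mathbb R^J:\text{ for some }v\in\mathcal V_x,\ y_j\le\tau v(s_j)-A_i(v)\text{ for all }j\}.$$
By Lemma 1 this is a convex cone. By (F1) it is a finite union of polyhedral cones, so it is polyhedral. Its polar cone
$$\mathcal C_i^\circ=\{b:\langle b,y\rangle\le0\text{ for all }y\in\mathcal C_i\}$$
consists of $0$ and the nonzero $b\ge0$ for which $(X,\Delta_i+D_b)$ is lc at $x$.

The vector $\mathbf c$ minimises $\sum e^{-\tau\beta k_j-y_j}$ on $\bigcap\mathcal C_i$. Differentiating gives
$$\langle p,\mathbf c\rangle=0,\qquad p\in\Big(\bigcap\mathcal C_i\Big)^\circ=\sum\mathcal C_i^\circ.$$
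Write $p=\sum p^i$ accordingly. The numbers $\langle p^i,\mathbf c\rangle$ are nonpositive with sum zero, so they all vanish. This proves part 1.

For each $i$ with $\mathbf c$ in the interior of $\mathcal C_i$, replace $v_i$ by a valuation with $c_i(s_j)>\mathbf c_j$ for all $j$. No entry of $\mathbf c$ decreases, so by minimality none changes. The basis is still minimising, hence adapted, and it follows that these indices are idle.

For any other $i$, there is $0\ne b\in\mathcal C_i^\circ$ with $\langle b,\mathbf c\rangle=0$. Then
$$0\ge\sum_jb_jc_i(s_j)\ge\langle b,\mathbf c\rangle=0.$$
So $v_i(D_b)=A_i(v_i)$, and $i$ is tight. ∎

Call $\tau$ *admissible* if there is a strictly decreasing sequence $\tau_\nu\to\tau$ in $T_M$ with
$$\tau_\nu^{n+1+\eta}\phi(\tau_\nu)\ge\tau^{n+1+\eta}\phi(\tau).$$

**Lemma 8.** For large $M$, admissible values exist. At an admissible $\tau$, every minimiser satisfies
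$$\tau\sum_jp_jk_j\le\frac{n+1-\eta}\beta .$$

*Proof.* The ratio of the endpoints of $T_M$ tends to infinity. By Lemma 6, the minimum of $\tau^{n+1+\eta}\phi(\tau)$ on $T_M$ is therefore not attained at the right endpoint. Any minimum point is then admissible.

Let $\tau$ be admissible and write $\tau_\nu=(1+\epsilon)\tau$. By Lemma 6,
$$\tau_\nu v_i(s)-A_i(v_i)=(1+\epsilon)c_i(s)+\epsilon A_i(v_i)\ge(1+\epsilon)c(s)+2\epsilon\eta.$$
Using the same basis and valuations at $\tau_\nu$, we get
$$(1+\epsilon)^{-(n+1+\eta)}\le\frac{\phi(\tau_\nu)}{\phi(\tau)}\le\sum_jp_je^{-\epsilon(\tau\beta k_j+c(s_j)+2\eta)}.$$
Compare first-order terms as $\epsilon\to0$, and use $\langle p,\mathbf c\rangle=0$. ∎

## 4. Positive-dimensional centres are negligible

Fix any $\tau\in T_M$ and a minimiser as in Lemma 7(2). Put $Z_i=Z(v_i)$. For $0\le k\le M$ define
$$G_{k,\lambda}=F^\lambda R_k/F^{>\lambda}R_k,\qquad N^i_{k,\lambda}=\{[s]\in G_{k,\lambda}:c_i(s)>\lambda\}.$$
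Then $\bigcap_iN^i=0$, and $N^i=G$ for idle $i$.

For $k+\ell\le M$, multiplication by $g\in R_\ell$ maps $G_{k,\lambda}$ to $G_{k+\ell,\lambda}$ and preserves each $N^i$. If $g$ vanishes on $Z_i$, then $gG\subset N^i$. If it does not, then $g[s]\in N^i$ exactly when $[s]\in N^i$.

For a family $E$ of subquotients of the $G_{k,\lambda}$, put
$$\operatorname{mass}(E)=\sum_{k,\lambda}w_{k,\lambda}\dim E_{k,\lambda},\qquad w_{k,\lambda}=\frac{e^{-\tau\beta k-\lambda}}{\phi(\tau)}.$$
Thus $\operatorname{mass}(G)=1$. Since $e^{-c(s_j)}\le\max_i e^{A_i(v_i)}\le\phi(\tau)$, we have $p_j\le e^{-\tau\beta k_j}$. Hence
$$\text{the degrees }k>M/2\text{ have total mass }O\big(M^{n+1}e^{-\beta M^{1/4}/2}\big)=o(1).\tag{4.1}$$

For fixed $\ell\ge1$ it follows that
$$\tau\ell\sum_{k,\lambda}w_{k,\lambda}\sum_{h\ge1}\dim E_{k-h\ell,\lambda}=\frac{\operatorname{mass}(E)}\beta+o(1).\tag{4.2}$$
Indeed, the coefficient of $w_{k,\lambda}\dim E_{k,\lambda}$ on the left is $\tau\ell\sum_{1\le h\le(M-k)/\ell}e^{-\tau\beta h\ell}$. This is at most $1/\beta$, and it tends to $1/\beta$ uniformly for $k\le M/2$.

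**Proposition 9.** If $Z_i\ne\{x\}$, then $\operatorname{mass}(G/N^i)=o(1)$.

*Proof.* This is clear for idle indices. In this proof, a *centre* means $Z_i$ for a non-idle $i$. For a centre $Z$, let $I_Z$ be the set of non-idle $i$ with $Z_i=Z$, and put
$$N^Z=\bigcap_{i\in I_Z}N^i,\qquad K^Z=\bigcap_{i\notin I_Z}N^i,\qquad\theta(Z)=\operatorname{mass}(G/N^Z).$$
Empty intersections mean $G$. Note that $K^Z\cap N^Z=0$. Fix $\rho'\in(\beta,\rho)$, independently of $M$, and let $Z$ be a centre of dimension $d\ge1$.

**Step 1. We show that**
$$\operatorname{mass}(K^Z)\ge\theta(Z)-\sum_{Z'\supsetneq Z}\theta(Z')-o(1),\tag{4.3}$$
where $Z'$ runs over centres.

Non-idle indices are tight. Multiplying sections given by Lemma 2, we obtain $g\in R_{\ell_1}$, with $\ell_1\le r(\tau M+C_1)$, that vanishes on every centre not containing $Z$ but does not vanish on $Z$.

Put $E=\bigcap_{Z'\supsetneq Z}N^{Z'}$. Then $gE\subset K^Z$, and the kernel of multiplication by $g$ lies in $N^Z$. Therefore, for $k+\ell_1\le M$,
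$$\dim K^Z_{k+\ell_1,\lambda}\ge\dim(G/N^Z)_{k,\lambda}-\dim(G/E)_{k,\lambda}.$$
We have $\tau\ell_1\to0$, and $\ell_1\le M/2$ for large $M$. Summing with weights and using (4.1) gives (4.3).

**Step 2. We show that**
$$\frac{\rho'}\beta\operatorname{mass}(K^Z)\le\theta(Z)+o(1).\tag{4.4}$$

Let $\mathfrak a_\lambda$ be the intersection of the valuation ideal sheaves $\{c_i\ge\lambda\}$ over $i\in I_Z$. Define $\mathfrak a_{>\lambda}$ in the same way with strict inequalities. All these valuations have centre $Z$, so
$$\mathcal Q_\lambda=\mathfrak a_\lambda/\mathfrak a_{>\lambda}$$
is a torsion-free coherent sheaf on $Z$. The natural map $G_{k,\lambda}\to H^0(Z,\mathcal Q_\lambda\otimes L^k)$ has kernel $N^Z_{k,\lambda}$, so it embeds $K^Z_{k,\lambda}$.

Take $z\in Z$ very general. Lemma 3 gives a basis of each $K^Z_{k,\lambda}$; let $W_{k,\lambda}$ be the sum of its orders at $z$. The integer $\ell$ in Lemma 3 is independent of $M$, $Z$ and $\lambda$. So (4.2) yields
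$$\tau\sum_{k,\lambda}w_{k,\lambda}W_{k,\lambda}\ge\frac{d\rho'}\beta\operatorname{mass}(K^Z)-o(1).\tag{4.5}$$

Next we perturb $v_i$ for each $i\in I_Z$. On some log resolution of $(X,\Delta_i)$, the valuation $v_i$ is monomial with positive weights along a stratum $S$ that maps onto $Z$. As $z$ is general, the fibre of $S\to Z$ over $z$ has a component of codimension $d$ in $S$ at whose generic point this map is smooth and no further boundary component passes.

At that generic point, complete the equations of $S$ to a regular system of parameters by adding lifts of $d$ coordinates of $Z$ at $z$. Keep the old weights, and give the new parameters weight $\epsilon$. For small $\epsilon>0$, the resulting valuation $v_i^\epsilon\in\mathcal V_z$ satisfies
$$A_i(v_i^\epsilon)=A_i(v_i)+d\epsilon,\qquad v_i^\epsilon\ge v_i\text{ on }\mathcal O_{X,z},\qquad v_i^\epsilon(\mathfrak m_z)\ge\epsilon .$$
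Leave the other valuations unchanged, and let $c^\epsilon$ be the new minimum function.

In each $G_{k,\lambda}$, take a basis of $N^Z_{k,\lambda}$ together with the chosen basis of $K^Z_{k,\lambda}$, and extend to a basis. Lift all these vectors to a basis adapted to $F$. For small $\epsilon$, a lift $s$ satisfies
$$c^\epsilon(s)\ge\begin{cases}\lambda&\text{if }[s]\in N^Z,\\ \lambda+\epsilon(\tau o-d)&\text{if }[s]\in K^Z\text{ has order }o\text{ at }z,\\ \lambda-d\epsilon&\text{otherwise.}\end{cases}$$
The first and third cases follow from $c_i^\epsilon\ge c_i-d\epsilon$ for $i\in I_Z$. In the second case, use $s\in\mathfrak m_z^o\mathfrak a_\lambda+\mathfrak a_{>\lambda}$ for $i\in I_Z$, and use $c_i(s)>\lambda$ for $i\notin I_Z$.

These inequalities bound the perturbed $\Phi$ above by a smooth function of $\epsilon$ whose value at $0$ is $\phi(\tau)$. By Lemma 5 the perturbed $\Phi$ is at least $\phi(\tau)$. So the derivative of that function at $0$ is nonnegative, which says
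$$\tau\sum_{k,\lambda}w_{k,\lambda}W_{k,\lambda}\le d\,\theta(Z).$$
Together with (4.5), this proves (4.4).

**Step 3.** Combining (4.3) and (4.4) gives
$$\Big(1-\frac\beta{\rho'}\Big)\theta(Z)\le\sum_{Z'\supsetneq Z}\theta(Z')+o(1).$$
The coefficient on the left is a fixed positive number, and there are at most $r$ centres. Descending induction on $\dim Z$ gives $\theta(Z)=o(1)$ for every positive-dimensional centre. Since $N^Z\subset N^i$ for $i\in I_Z$, the proposition follows. ∎

## 5. Proof of Theorem B

### Part 1

Take $M$ large, $\tau$ admissible, and $\mathbf v$ as in Lemma 7(2). Put$$N=\bigcap_{i:\,Z_i\ne\{x\}}N^i.$$
By Proposition 9, $\operatorname{mass}(N)=1-o(1)$.

**Removing a divisor that misses $x$.** By (2.1), fix $g\in R_\ell$ with $\ell\ge1$ and $g(x)\ne0$, independently of $M$. Multiplication by $g$ does not change any $c_i$. In each $R_k$, choose a basis adapted to both of the following filtrations:

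- the filtration $F$, refined by the preimages of the subspaces $N_{k,\lambda}$;
- the filtration by the subspaces $g^hR_{k-h\ell}$.

With this basis we still have a minimiser. Write $s_j=g^{h_j}s'_j$ with $h_j$ maximal, and put $k_j'=k_j-\ell h_j$.

The sections $s_j/g^h$ with $k_j=k$ and $h_j\ge h$ form a basis of $R_{k-h\ell}$. Since adapted bases minimise $\sum e^{-c}$,
$$\sum_{j:\,k_j=k,\ h_j\ge h}p_j\ge\sum_\lambda w_{k,\lambda}\dim G_{k-h\ell,\lambda}.$$
Summing over $k$ and $h\ge1$ and applying (4.2) gives $\tau\ell\sum_jp_jh_j\ge1/\beta-o(1)$. Subtracting this from the bound in Lemma 8 gives
$$\tau\sum_jp_jk_j'\le\frac{n-\eta}\beta+o(1).\tag{5.1}$$

**Choosing the index.** Call $j$ *good* if the class of $s_j$ lies in $N$. Apply Lemma 7(1) to the present basis. Let $I$ be the set of $i$ such that $p^i_j>0$ for some good $j$. Then
$$\sum_{i\in I}|p^i|\ge\operatorname{mass}(N)=1-o(1).$$
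By (5.1) and (3.1), for large $M$ there is $i_0\in I$ such that, with $b=p^{i_0}$, the divisor
$$D_0=\frac\tau{|b|}\sum_jb_j\operatorname{div}s'_j$$
has degree $t_0<n/\rho$. Near $x$ it equals $D_b$, so $(X,\Delta_{i_0}+D_0)$ is lc at $x$. For every $i$,
$$v_i(D_0)-A_i(v_i)=\frac1{|b|}\sum_jb_jc_i(s_j)\ge\frac{\langle b,\mathbf c\rangle}{|b|}=0.\tag{5.2}$$
If $Z_i\ne\{x\}$, the inequality is strict, because some good $j$ has $b_j>0$ and $c_i(s_j)>c(s_j)$.

**Isolating $x$.** By (2.1), for some $\ell_2$ the sections of $R_{\ell_2}$ vanishing at $x$ have no other common zero near $x$. Choose a rational $\delta\in(0,1)$ with $t_0+\delta\ell_2<n/\rho$. By (5.2) and its strict case,
$$v_i(D_0)+\delta v_i(\mathfrak m_x)>A_i(v_i)\quad\text{for all }i.$$
Shrink $D_0$ to $D_1$, preserving these inequalities. Then $(X,\Delta_{i_0}+D_1)$ is klt at $x$.

Let $T$ be a general member of $|\ell_2L|$ through $x$, and put $D=D_1+\delta T$. The valuations $v_i$ show that no $(X,\Delta_i+D)$ is klt at $x$. By Bertini's theorem, $(X,\Delta_{i_0}+D)$ is klt on a punctured neighbourhood of $x$. ∎

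### Part 2

Run §§3–4 with $r=1$ at each of $x$ and $y$, using common constants $C_0,\eta,\beta$. Denote the two minimum functions by $\phi_x$ and $\phi_y$. Choose $\tau\in T_M$ minimising
$$\tau^{n+1+\eta}\max\{\phi_x(\tau),\phi_y(\tau)\}.$$
By Lemma 6, $\tau$ is not the right endpoint when $M$ is large. After possibly exchanging $x$ and $y$, the maximum equals $\phi_x$ along a sequence strictly decreasing to $\tau$. By continuity, $\phi_x(\tau)\ge\phi_y(\tau)$, and $\tau$ is admissible for $\phi_x$.

Let $v$ and $w$ be minimising valuations at $x$ and $y$ as in Lemma 7(2), with functions $c^x$ and $c^y$. When $r=1$ we have $N^1=0$, so Proposition 9 forces $Z(v)=\{x\}$ and $Z(w)=\{y\}$ for large $M$.

Choose a basis adapted to both filtrations, so that it is minimising for both problems. Let $p$ be the weights for $v$, and put $D_0=D_p$. By Lemmas 7 and 8 and (3.1), the pair $(X,\Delta_x+D_0)$ is lc at $x$, we have $v(D_0)=A_{\Delta_x}(v)$, and $D_0$ has degree less than $(n+1)/\rho$.

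Since $\sum p_jc^x(s_j)=0$, Jensen's inequality gives
$$1\ge\frac{\phi_y(\tau)}{\phi_x(\tau)}=\sum_jp_je^{c^x(s_j)-c^y(s_j)}\ge\exp\big(A_{\Delta_y}(w)-w(D_0)\big).$$
Hence $w(D_0)\ge A_{\Delta_y}(w)$.

Now repeat the last step of Part 1, taking $T$ general through both $x$ and $y$. By (2.1), that linear system can be chosen free on a punctured neighbourhood of $x$. ∎

## 6. Proofs of Theorem A and Corollary C

**Reduction to $U=X$.** Choose a resolution $\pi:X_1\to X$ that is an isomorphism over $U$ and for which the complement of $U\setminus B$ is a normal crossing divisor. Resolve $Y\dashrightarrow X_1$ to $f_1:Y_1\to X_1$ without changing $f^{-1}(U)$. Grauert–Riemenschneider vanishing and Kollár's decomposition and torsion-freeness theorems [Ko] give
$$\pi_*R^qf_{1*}\omega_{Y_1}=R^qf_*\omega_Y.$$
The numerical hypotheses hold for $\pi^*L$ by the projection formula. So we may assume $U=X$.

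**The input from [K].** By [K, Lemma 3.5], the bundle $R^qf_*\omega_{Y/X}$ has, near each point, an analytic frame $(e_j)$ with growth divisors $\Delta_j=\operatorname{ord}(e_j)$. These are combinations of the components of $B$ through that point, with rational coefficients in $[0,1)$. In particular, each $(X,\Delta_j)$ is a klt pair.

Let $D$ be an effective $\mathbb Q$-divisor with $L-D$ nef and big. Let $\mu:X'\to X$ be a log resolution of $B+D$, and put $L'=\mu^*(L-D)$. By [K, Lemma 4.1 and Theorem 4.2], there is a sheaf $\mathcal E$ on $X'$ with no higher cohomology, given over each such neighbourhood by
$$\mathcal E=\bigoplus_j\omega_{X'}\big(\lceil L'-\mu^*\Delta_j\rceil\big)\,\mu^*e_j .$$
To match the notation of [K], consider a boundary component along which $L'$ and $\mu^*\Delta_j$ have coefficients $l$ and $o$. The sum in [K, Theorem 4.2] allows the coefficient of $\mu^*e_j$ a pole of order
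$$\max_t\big(\lceil l-1+t\rceil-\lfloor t+o\rfloor\big)=\lceil l-o\rceil .$$

Put $\mathcal F_D=\mu_*\mathcal E\subset\mathcal F$, and trivialise $\omega_X\otimes L$ locally. The Leray spectral sequence and the definition of multiplier ideals give
$$H^1(X,\mathcal F_D)=0,\qquad\mathcal F_D=\bigoplus_j\mathcal J(X,\Delta_j+D)\,e_j\ \text{ locally}.\tag{6.1}$$

**Proof of Theorem A(1).** Suppose a nonzero linear form $\xi$ on $\mathcal F|_x$ kills all global sections. Put
$$I=\{j:\xi(e_j(x))\ne0\}.$$
Apply Theorem B(1), with $\rho=n$, to the boundaries $\Delta_j$ for $j\in I$. We obtain $D\sim_{\mathbb Q}tL$ with $t<1$ such that $\mathcal J(X,\Delta_j+D)\subset\mathfrak m_x$ for all $j\in I$. For some $i\in I$, this ideal is trivial on a punctured neighbourhood of $x$.

The class of $e_i$ in $\mathcal F/\mathcal F_D$ is therefore supported at $x$, and it extends by zero to a global section. By (6.1) and GAGA, it lifts to $s\in H^0(X,\mathcal F)$. Near $x$,
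$$s=e_i+\sum_jg_je_j,\qquad g_j(x)=0\ \text{ for all }j\in I.$$
Hence $\xi(s(x))=\xi(e_i(x))\ne0$, a contradiction. ∎

**Proof of Theorem A(2).** Suppose a nonzero form $(\xi_x,\xi_y)$ kills all global sections. By part 1, both components are nonzero.

At most one component of $B$ passes through $x$, so the growth divisors at $x$ are totally ordered. Among the frame elements not killed by $\xi_x$, choose one with the smallest growth divisor, and call that divisor $\Delta_x$. Define $\Delta_y$ in the same way.

Apply Theorem B(2) with $\rho=n+1$. By (6.1) and the minimal choices, both $\xi_x$ and $\xi_y$ kill $\mathcal F_D$. At one of the two points, the class of the chosen frame element in $\mathcal F/\mathcal F_D$ has isolated support. Extend it by zero and lift it as before. The lift is not killed by $(\xi_x,\xi_y)$, a contradiction. ∎

**Proof of Corollary C.** Repeat these two arguments with $\mathcal F=\mathcal O_X(P)$ and $\mathcal F_D=\mathcal J(X,\Delta+D)\otimes\mathcal O_X(P)$. Nadel vanishing replaces (6.1). ∎

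## 7. The normal crossing hypothesis cannot be dropped

The following uses Miranda's surfaces. I include it to show sharpness and claim no priority for it.

**Proposition 10.** For every $m\ge1$ there are a surjective morphism $f:Y\to X$ of smooth projective surfaces and an ample divisor $H$ on $X$ such that $f_*\omega_Y\otimes\mathcal O_X(mH)$ is not globally generated.

*Proof.* Fix $k>\max\{m,2\}$. Take an irreducible plane curve of degree $k+1$ with an ordinary $k$-fold point $x$. It is rational and smooth elsewhere.

As in [L, §5.2], place it in a general pencil, all of whose members are integral, and blow up the base points. This gives a fibred surface $X$ with our curve as a fibre $C$ and with an exceptional section $S$. The divisor $H=2C+S$ is ample by Nakai's criterion, and $H\cdot C=1$.

Let $\mu:X'\to X$ be the blow-up of $x$. Let $C'\cong\mathbb P^1$ be the strict transform of $C$, and put $\nu=\mu|_{C'}$. For $a\gg0$, the divisor $a\mu^*H+C'$ is very ample. Let $T$ be a general member of its linear system, so that
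$$a(C'+\mu^*H)\sim(a-1)C'+T.$$
Let $Y$ be a resolution of the associated cyclic cover of degree $a$. It is irreducible because $T$ has multiplicity one.

By the cyclic cover formula [EV, §3], the sheaf $\omega_{X'}(C'+\mu^*H)$ is a direct summand of the direct image of $\omega_Y$ on $X'$. Since $R^1\mu_*\omega_{X'}=0$, adjunction gives a surjection $\mu_*\omega_{X'}(C')\to\nu_*\omega_{C'}$. Thus $f_*\omega_Y\otimes\mathcal O_X(mH)$ surjects onto $\nu_*\mathcal O_{\mathbb P^1}(m-1)$.

This quotient has an $m$-dimensional space of sections, while its fibre at $x$ has dimension at least $k>m$. So it is not globally generated, and neither is $f_*\omega_Y\otimes\mathcal O_X(mH)$. ∎

## References used in the proofs

- [A] F. Ambro, *Variation of log canonical thresholds in linear systems*, IMRN (2016).
- [B] C. Birkar, *The augmented base locus of real divisors over arbitrary fields*, Math. Ann. 368 (2017).
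- [EV] H. Esnault and E. Viehweg, *Lectures on Vanishing Theorems*, Birkhäuser, 1992.
- [JM] M. Jonsson and M. Mustață, *Valuations and asymptotic invariants for sequences of ideals*, Ann. Inst. Fourier 62 (2012).
- [K] Y. Kawamata, *On a relative version of Fujita's freeness conjecture*, in *Complex Geometry*, Springer, 2002.
- [Ko] J. Kollár, *Higher direct images of dualizing sheaves I, II*, Ann. of Math. 123, 124 (1986).
- [KM] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [L] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
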